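\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\nleq}{\nleqslant}
\newcommand{\mbf}{\mathbf}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\begin{abstract}
We give a negative answer to the question of whether every orthomodular lattice embeds into a complete orthomodular lattice. Firstly, we construct a three-generated modular ortholattice which has no embedding into any $\sigma$-complete orthomodular lattice. Secondly, we show that all members of a variety of modular ortholattices have orthomodular completions if and only if its subdirectly irreducible members have bounded height. Thirdly, we exhibit a quasi-identity which is true in all $\sigma$-complete orthomodular lattices and false in a modular ortholattice. Finally, we show that it is undecidable whether a finitely presented orthomodular lattice has a completion.
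\end{abstract}

\title{Orthomodular Lattices without Completions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Completions are among the oldest tools in the study of ordered structures. Every lattice embeds into a complete lattice, and the same is true within the classes of Boolean algebras and of ortholattices. Between these two classes lie the orthomodular lattices, the algebras of quantum logic, for which our standard reference is \cite{kalmbach}. The motivating examples are complete: they are the lattice $\mbf L(H)$ of closed subspaces of a Hilbert space $H$ and the projection lattices of von Neumann algebras.

By a \emph{completion} of an orthomodular lattice we mean an embedding, preserving $\vee$, $\wedge$ and $'$, into a complete orthomodular lattice. Nothing is required of infinite joins. We consider three problems:
\begin{enumerate}[(A)]
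\item Does every orthomodular lattice have a completion?
\item In which varieties does every member have a completion?
\item Can the orthomodular lattices with a completion be recognized, either by first-order axioms or by an algorithm?
\end{enumerate}

Problem (A) is one of the long-standing open problems of the subject; see the surveys \cite{BH, survey, HW}. The usual constructions are known to fail. Adams \cite{adams}, building on Amemiya and Araki \cite{AA}, showed that the Dedekind-MacNeille completion of a modular ortholattice need not be orthomodular, and Harding gave further examples \cite{H91}. The canonical completion does not preserve orthomodularity either \cite{H98}. Moreover, it follows from Kaplansky's theorem \cite{kaplansky} that some modular ortholattices have no \emph{modular} completion. These results do not decide (A). For instance, the finite-dimensional subspaces of an inner product space, together with their orthocomplements, provide the standard examples for \cite{adams} and \cite{kaplansky}, but they embed into $\mbf L(H)$, where $H$ is the metric completion of the space.

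On the positive side, Bruns, Greechie, Harding and Roddy \cite{BGHR} proved that a variety generated by a finite orthomodular lattice is closed under Dedekind-MacNeille completions. Harding \cite{H93} extended this to varieties generated by orthomodular lattices of bounded height.

Our main result is that the answer to (A) is negative, even if only countable joins are required to exist.

\begin{theorem}\label{main_theorem}
There is a three-generated modular ortholattice which cannot be embedded into any $\sigma$-complete orthomodular lattice. It can be chosen in the variety generated by the lattices $\mbf L(\R^n)$, $n<\omega$.
\end{theorem}

The number three is optimal, since two-generated orthomodular lattices are finite.

The idea of the proof comes from the work of Nation and Paolini on free lattices \cite[Section~4]{NP}. They separate a free lattice from its Dedekind-MacNeille completion by means of a unary polynomial. This polynomial has a fixed point in the completion, by the Knaster-Tarski theorem \cite{tarski}, but has none in the free lattice. To rule out all completions at once, we need a fixed point whose absence persists in every orthomodular extension. We use a polynomial built from two Sasaki projections. Its fixed points are the elements commuting with two given elements, and so they obey a distributive law in every orthomodular lattice. In our example the iterates of the polynomial stay within an interval $[a,b]$, while this distributive law forbids a fixed point in $[a,b]$.

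The same construction answers (B) for modular ortholattices, where it gives a converse to Harding's theorem.

\begin{theorem}\label{variety_theorem}
For a variety $\mathcal V$ of modular ortholattices the following are equivalent:
\begin{enumerate}[(1)]
\item every member of $\mathcal V$ embeds into a $\sigma$-complete orthomodular lattice;
\item $\mathcal V$ is closed under Dedekind-MacNeille completions;
\item there is a finite bound on the heights of the subdirectly irreducible members of $\mathcal V$.
\end{enumerate}
\end{theorem}

We then turn to (C). In Corollary~\ref{ultrapower} we show that an ultrapower of $\mbf L(\ell^2)$ has no completion, so that having a completion is not a first-order property. The obstruction used there consists of infinitely many inequalities. One might therefore still hope that every orthomodular lattice embeds into an ultraproduct of complete ones. This also fails.

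\begin{theorem}\label{quasi_theorem}
There is a quasi-identity in six variables which holds in every $\sigma$-complete orthomodular lattice and fails in a modular ortholattice. Consequently, there is a finitely presented orthomodular lattice which has no completion and is not residually finite.
\end{theorem}

\begin{theorem}\label{last_theorem}
There is no algorithm which decides, given a finite presentation of an orthomodular lattice, whether that lattice has a completion.
\end{theorem}

The proof of Theorem~\ref{last_theorem} passes through a finitely presented orthomodular lattice with unsolvable word problem (Proposition~\ref{word_problem}). Related undecidability results are due to Roddy \cite{roddy} for modular ortholattices and to Fritz \cite{fritz} for Hilbert lattices. We do not know a reference for the variety of all orthomodular lattices, and so we include a proof. Our arguments say nothing about the word problem for \emph{free} orthomodular lattices, and they leave the following open.

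\begin{question}
Is there an identity which holds in all complete orthomodular lattices but not in all orthomodular lattices? Does every $\sigma$-complete orthomodular lattice have a completion?
\end{question}

\section{Notation}

Algebras are denoted by $\mbf K$, $\mbf L$, and so on. An \emph{ortholattice} is a bounded lattice with an order-reversing involution $'$ such that $x\wedge x'=0$ and $x\vee x'=1$. It is \emph{orthomodular} if $x\leq y$ implies $y=x\vee(y\wedge x')$. Modular ortholattices are orthomodular. Subalgebras, congruences and embeddings always refer to the language $\{\vee,\wedge,{}',0,1\}$. A lattice is \emph{$\sigma$-complete} if each of its countable subsets has a join. Its \emph{height} is the supremum of the lengths of its finite chains.

We write $x\perp y$ for $x\leq y'$, and we say that $x$ \emph{commutes} with $y$ if $x=(x\wedge y)\vee(x\wedge y')$. The \emph{Sasaki projection} onto $s$ is the unary polynomial
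\[ \varphi_s(x)=s\wedge(x\vee s'). \]
In $\mbf L(H)$, the element $\varphi_s(x)$ is the closure of the image of $x$ under the orthogonal projection onto $s$, and two subspaces commute if and only if their orthogonal projections do. A \emph{$p$-ideal} is a lattice ideal closed under all Sasaki projections.

\begin{fact}[\cite{kalmbach}]\label{basic_fact}
Let $\mbf L$ be an orthomodular lattice.
\begin{enumerate}[(1)]
\item Commutation is symmetric, and comparable or orthogonal elements commute. The elements commuting with a given element form a subalgebra.
\item (Foulis-Holland) If one of three elements commutes with the other two, then the three generate a distributive sublattice.
\item The map $\theta\mapsto 0/\theta$ is an isomorphism from the congruence lattice of $\mbf L$ onto the lattice of its $p$-ideals.
\end{enumerate}
\end{fact}

The next lemma is also classical.

\begin{lemma}\label{sasaki}
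Let $s,u,x$ be elements of an orthomodular lattice.
\begin{enumerate}[(1)]
\item $\varphi_s$ fixes every element below $s$ and preserves all existing joins.
\item $x$ commutes with $s$ if and only if $\varphi_s(x)\leq x$.
\item If $s$ commutes with $u$, then $\varphi_s\varphi_u=\varphi_{s\wedge u}=\varphi_u\varphi_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Orthomodularity gives $\varphi_s(y)=y$ for $y\leq s$, and also $x\vee s'=s'\vee\varphi_s(x)$. Hence $\varphi_s(x)\leq y$ if and only if $x\leq s'\vee(s\wedge y)$. Thus $\varphi_s$ has a right adjoint, and so it preserves existing joins.

(2) If $x$ commutes with $s$, then $\varphi_s(x)=s\wedge x$ by Fact~\ref{basic_fact}(2). Conversely, suppose that $\varphi_s(x)\leq x$. We have $s\wedge\varphi_s(x)'=\varphi_s(s\wedge x')=s\wedge x'$. Therefore $s=\varphi_s(x)\vee(s\wedge x')\leq(s\wedge x)\vee(s\wedge x')$.

(3) The element $u$ commutes with both $s'$ and $x\vee u'$. By Fact~\ref{basic_fact}(2),
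\[ \varphi_s\varphi_u(x)=s\wedge(u\vee s')\wedge(x\vee u'\vee s')=(s\wedge u)\wedge(x\vee(s\wedge u)'). \qedhere\]
\end{proof}

\section{Fixed points and completions}

In this section we prove Theorem~\ref{main_theorem}.

\begin{notation}
Given elements $s,t$ of an orthomodular lattice, we let
\[ p_{s,t}(x)=x\vee\varphi_s(x)\vee\varphi_t(x). \]
We write $p$ for $p_{s,t}$ when $s$ and $t$ are clear, and $p^n$ for its $n$-th iterate.
\end{notation}

\begin{lemma}\label{fixed_points}
Let $\mbf K$ be an orthomodular lattice and let $s,t,a,x\in K$.
\begin{enumerate}[(1)]
\item $p(x)=x$ if and only if $x$ commutes with $s$ and $t$. In that case
\[ x\wedge(s\vee t)=(x\wedge s)\vee(x\wedge t). \]
\item If $\mbf K$ is $\sigma$-complete, then $\bigvee_{n<\omega}p^n(a)$ is the least fixed point of $p$ above $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma~\ref{sasaki}(2) and Fact~\ref{basic_fact}(2). For (2), note that the sequence $p^n(a)$ is increasing and that $p$ preserves joins, by Lemma~\ref{sasaki}(1). So the join of the sequence is a fixed point. As $p$ is order-preserving, any fixed point above $a$ is above every $p^n(a)$.
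\end{proof}

\begin{definition}\label{obstruction}
Let $n<\omega$. A quadruple $(s,t,a,b)$ in an orthomodular lattice is an \emph{$n$-obstruction} if:
\begin{enumerate}[(1)]
\item $0<a\leq s\vee t$;
\item $a\wedge\big((b\wedge s)\vee(b\wedge t)\big)=0$;
\item $p_{s,t}^n(a)\leq b$.
\end{enumerate}
It is an \emph{obstruction} if it is an $n$-obstruction for every $n<\omega$.
\end{definition}

Notice that an $n$-obstruction is a $k$-obstruction for all $k\leq n$. Notice also that the conditions are quantifier-free, and so they are preserved by embeddings.

\begin{proposition}\label{no_completion}
An orthomodular lattice which contains an obstruction cannot be embedded into a $\sigma$-complete orthomodular lattice.
\end{proposition}

\begin{proof}
Otherwise some $\sigma$-complete orthomodular lattice contains an obstruction $(s,t,a,b)$. Let $x=\bigvee_n p^n(a)$. Then $a\leq x\leq b$, and Lemma~\ref{fixed_points} gives
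\[ a\leq x\wedge(s\vee t)=(x\wedge s)\vee(x\wedge t)\leq(b\wedge s)\vee(b\wedge t). \]
By condition (2) we get $a=0$, contradicting condition (1).
\end{proof}

It remains to find $n$-obstructions for arbitrarily large $n$. We use a weak form of the frames of von Neumann \cite{vN}.

\begin{definition}\label{path}
Let $m$ be an odd positive integer. An \emph{$m$-path} in a modular ortholattice consists of pairwise orthogonal nonzero elements $e_0,\dots,e_m$ and of elements $c_1,\dots,c_m$ such that, for $1\leq i\leq m$,
\[ c_i\leq e_{i-1}\vee e_i,\qquad e_{i-1}\leq c_i\vee e_i,\qquad c_i\wedge e_{i-1}=0. \]
Given an $m$-path, we put $c_{m+1}=e_m$ and
\[ s=c_1\vee c_3\vee\dots\vee c_m,\qquad t=c_2\vee c_4\vee\dots\vee c_{m+1},\qquad a=e_0,\qquad b=e_m'. \]
\end{definition}

\begin{example}\label{example}
Let $\eps_0,\dots,\eps_m$ be the standard basis of $\R^{m+1}$. The lines $e_i=\R\eps_i$ and $c_i=\R(\eps_{i-1}+\eps_i)$ form an $m$-path in $\mbf L(\R^{m+1})$. In this case
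\begin{align*}
s&=\{\xi:\xi_0=\xi_1,\ \xi_2=\xi_3,\ \dots,\ \xi_{m-1}=\xi_m\},\\
t&=\{\xi:\xi_0=0,\ \xi_1=\xi_2,\ \dots,\ \xi_{m-2}=\xi_{m-1}\}.
\end{align*}
The same formulas define an $m$-path in $\mbf L(\mathbb C^{m+1})$.
\end{example}

\begin{lemma}\label{path_lemma}
In the context of Definition~\ref{path}, $(s,t,a,b)$ is an $(m-1)$-obstruction. Furthermore, if $r=e_0\vee e_m$, then $a=r\wedge t'$ and $b=(r\wedge t)'$.
\end{lemma}

\begin{proof}
For $0\leq k\leq m$ let $E_k=e_0\vee\dots\vee e_k$ and $C_k=c_1\vee\dots\vee c_k$, where $C_0=0$. Thus $C_k\leq E_k$. We check the three conditions of Definition~\ref{obstruction}.

(1) We have $e_m\leq t$ and $e_{i-1}\leq c_i\vee e_i$. By downward induction every $e_i$ is below $s\vee t$. In particular $0<a\leq s\vee t$.

(2) Let $1\leq k\leq m$. By modularity $e_k'\wedge(e_{k-1}\vee e_k)=e_{k-1}$, and hence $e_k'\wedge c_k\leq e_{k-1}\wedge c_k=0$. Since $C_{k-1}\leq e_k'$, modularity also gives
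\begin{equation}\tag{$\star$}
e_k'\wedge C_k=C_{k-1}\vee(e_k'\wedge c_k)=C_{k-1}.
\end{equation}
As $s\leq C_m$, the case $k=m$ shows that $b\wedge s\leq C_{m-1}$. As $t\leq C_{m-1}\vee e_m$, we also have $b\wedge t\leq C_{m-1}\vee(b\wedge e_m)=C_{m-1}$. Finally, $e_0\leq e_k'$ for $k\geq1$, so $(\star)$ gives $e_0\wedge C_k=e_0\wedge C_{k-1}$. It follows that $a\wedge C_{m-1}=a\wedge C_0=0$.

(3) We have $c_i\leq E_k$ for $i\leq k$, and $c_i\perp E_k$ for $k+2\leq i\leq m+1$. So $E_k$ commutes with every $c_i$ with $i\neq k+1$. Therefore $E_k$ commutes with $t$ when $k$ is even, and with $s$ when $k$ is odd. For $k<m$, each of $s$ and $t$ thus commutes with one of $E_k$ and $E_{k+1}$. By Lemma~\ref{sasaki}(2), $p(E_k)\leq E_{k+1}$. Hence $p^{m-1}(a)\leq E_{m-1}\leq b$.

The last assertion follows by modularity from $e_0\perp t$ and $e_m\leq t$.
\end{proof}

\begin{proposition}\label{variety_prop}
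Let $\mathcal V$ be a variety of modular ortholattices such that, for every odd $m$, some member of $\mathcal V$ contains an $m$-path. Then $\mathcal V$ has a three-generated member which contains an obstruction.
\end{proposition}

\begin{proof}
For odd $m$ choose $\mbf L_m\in\mathcal V$ with an $m$-path, and let $s_m,t_m,a_m,b_m,r_m$ be the elements of Lemma~\ref{path_lemma}. Let $\mbf L\in\mathcal V$ be the quotient of $\prod_m\mbf L_m$ obtained by identifying sequences which agree for all but finitely many $m$. Let $s,t,a,b,r$ be the classes of the five sequences above.

For each $n$, the quadruple $(s_m,t_m,a_m,b_m)$ is an $n$-obstruction whenever $m>n$. Hence $(s,t,a,b)$ is an obstruction in $\mbf L$. It lies in the subalgebra generated by $s$, $t$ and $r$.
\end{proof}

Theorem~\ref{main_theorem} follows from Example~\ref{example} and Propositions~\ref{variety_prop} and~\ref{no_completion}.

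\begin{corollary}\label{ultrapower}
Let $H$ be an infinite-dimensional real or complex Hilbert space, and let $\mathcal U$ be a nonprincipal ultrafilter on $\omega$. Then $\mbf L(H)^\omega/\mathcal U$ has no completion. In particular, the class of orthomodular lattices with a completion is not closed under elementary equivalence.
\end{corollary}

\begin{proof}
Let $E$ be a finite-dimensional subspace of $H$. Joins, meets and Sasaki projections of subspaces of $E$ are the same in $\mbf L(E)$ as in $\mbf L(H)$. By Example~\ref{example} and Lemma~\ref{path_lemma}, $\mbf L(H)$ therefore contains an $n$-obstruction for every $n$. The sequence of these quadruples defines an obstruction in the ultrapower.
\end{proof}

\section{Varieties of modular ortholattices}

To prove Theorem~\ref{variety_theorem} we need paths in subdirectly irreducible algebras. The next lemma is a version of a standard fact on perspectivity in complemented modular lattices (cf.~\cite{maeda, vN}). We prove it in the form in which it will be used.

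\begin{lemma}\label{perspective}
Let $e,f$ be nonzero elements of a subdirectly irreducible modular ortholattice $\mbf L$. Then there are $f_1,c\in L$ such that
\[ 0<f_1\leq f,\qquad c\leq f_1\vee e,\qquad f_1\leq c\vee e,\qquad c\wedge f_1=0. \]
\end{lemma}

\begin{proof}
Say that $y$ and $z$ are \emph{separated} if $(x\vee y)\wedge(x\vee z)=x$ for all $x\in L$. Let $I_z$ be the set of elements separated from $z$. We first show that $I_z$ is a $p$-ideal.

Clearly $I_z$ contains $0$ and is closed downward. If $y_1,y_2\in I_z$, then
\[ (x\vee y_1\vee y_2)\wedge(x\vee z)\leq(x\vee y_1\vee y_2)\wedge(x\vee y_1\vee z)=x\vee y_1. \]
The left-hand side is thus below $(x\vee y_1)\wedge(x\vee z)=x$, and so $y_1\vee y_2\in I_z$.

Now let $y\in I_z$ and $g=\varphi_r(y)$ for some $r\in L$. Fix $x\in L$ and put $h=g\wedge(x\vee z)$. As $(x\vee g)\wedge(x\vee z)=x\vee h$, we have to show that $h\leq x$. Note that $h\leq r'\vee y$ and $h\wedge r'=0$. Let
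\[ x_1=x\wedge(h\vee z),\qquad x_2=r'\wedge(h\vee y). \]
By modularity, $h\leq x_1\vee z$ and $h\leq x_2\vee y$. Since $y$ and $z$ are separated, it follows that $h\leq x_1\vee x_2$. For the same reason,
\[ x_2\wedge(h\vee z)=r'\wedge(h\vee y)\wedge(h\vee z)=r'\wedge h=0. \]
Hence $h\leq(x_1\vee x_2)\wedge(h\vee z)=x_1\leq x$, as required.

Suppose that $e$ and $f$ were separated. Then $I_f$ and $\bigcap_{y\in I_f}I_y$ would be $p$-ideals containing $e$ and $f$, respectively. Their intersection is $\{0\}$, because only $0$ is separated from itself. By Fact~\ref{basic_fact}(3), this contradicts subdirect irreducibility.

So there is $x$ with $x<(x\vee e)\wedge(x\vee f)=x\vee f_0$, where $f_0=f\wedge(x\vee e)$. Put $f_1=f_0\wedge(f_0\wedge x)'$. Then $f_1\neq0$, since $f_0\nleq x$. Also $f_1\wedge x=0$ and $f_1\leq x\vee e$. By modularity, $c=x\wedge(f_1\vee e)$ has the required properties.
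\end{proof}

\begin{fact}[\cite{H93}]\label{harding_fact}
If a variety is generated by orthomodular lattices with a common finite bound on the lengths of their chains, then it contains the Dedekind-MacNeille completion of each of its members.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{variety_theorem}]
The implication from (3) to (2) is Fact~\ref{harding_fact}, and that from (2) to (1) is clear.

Suppose that (3) fails, and let $m$ be odd. Some subdirectly irreducible member of $\mathcal V$ has a chain $x_0<\dots<x_{m+1}$. The elements $d_i=x_{i+1}\wedge x_i'$, for $0\leq i\leq m$, are nonzero and pairwise orthogonal. Put $e_m=d_m$. For $i=m,\dots,1$ in turn, apply Lemma~\ref{perspective} with $e=e_i$ and $f=d_{i-1}$, and call the resulting elements $e_{i-1}$ and $c_i$. This produces an $m$-path. By Propositions~\ref{variety_prop} and~\ref{no_completion}, (1) fails.
\end{proof}

\section{The universal theory of complete orthomodular lattices}

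In this section we prove Theorem~\ref{quasi_theorem}. The plan is to replace the infinitely many inequalities $p^n(a)\leq b$ by finitely many relations. For this we introduce a second pair of elements $u,v$ which commute with $s$ and $t$.

\begin{notation}\label{chi}
We write $x\leftrightarrow y$ for $(x\wedge y)\vee(x'\wedge y')$. Let $\chi$ be the quasi-identity in the variables $s,t,u,v,a,z$ whose hypotheses are:
\begin{enumerate}[(1)]
\item each of $s,t,a$ commutes with each of $u,v$;
\item $z$ commutes with $s\leftrightarrow u$ and with $t\leftrightarrow v$;
\item $a\perp z$ and $a\leq s\vee t$;
\end{enumerate}
and whose conclusion is $a\leq(z'\wedge s)\vee(z'\wedge t)$.
\end{notation}

\begin{lemma}\label{chi_holds}
The quasi-identity $\chi$ holds in every $\sigma$-complete orthomodular lattice.
\end{lemma}

\begin{proof}
Assume the hypotheses of $\chi$. Let $q=p_{u,v}$ and $y=\bigvee_n q^n(z)$. By Lemma~\ref{fixed_points}, $y$ is the least element above $z$ which commutes with $u$ and $v$. In particular $y\leq a'$. We claim that $y$ also commutes with $s$ and $t$.

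Let $w=s\leftrightarrow u$. Since $s$ and $u$ commute, they generate a Boolean subalgebra, in which $s\wedge w=u\wedge w$ and $s\wedge w'=u'\wedge w'$. For $x\leq w$, Lemma~\ref{sasaki} gives
\[ \varphi_s(x)=\varphi_s\varphi_w(x)=\varphi_{s\wedge w}(x)=\varphi_{u\wedge w}(x)=\varphi_u\varphi_w(x)=\varphi_u(x). \]
In the same way, $\varphi_s(x)=\varphi_{u'}(x)$ for $x\leq w'$. As $z=(z\wedge w)\vee(z\wedge w')$, we obtain
\[ \varphi_s(z)=\varphi_u(z\wedge w)\vee\varphi_{u'}(z\wedge w')\leq\varphi_u(y)\vee\varphi_{u'}(y)\leq y. \]
By Lemma~\ref{sasaki}(1) and (3), the maps $\varphi_s$ and $q$ commute. Hence
\[ \varphi_s(y)=\bigvee_n\varphi_s(q^n(z))=\bigvee_n q^n(\varphi_s(z))\leq\bigvee_n q^n(y)=y. \]
So $y$ commutes with $s$. The argument for $t$ is the same, with $v$ in place of $u$.

Thus $y'$ commutes with $s$ and $t$, and $a\leq y'\leq z'$. By Lemma~\ref{fixed_points}(1),
\[ a\leq y'\wedge(s\vee t)=(y'\wedge s)\vee(y'\wedge t)\leq(z'\wedge s)\vee(z'\wedge t). \qedhere\]
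\end{proof}

\begin{lemma}\label{chi_fails}
The quasi-identity $\chi$ fails in a modular ortholattice $\mbf M$.
\end{lemma}

\begin{proof}
Fix an odd $m$ and let $V=V_m=\R^{m+1}$. Denote by $s_0$ and $t_0$ the two subspaces displayed in Example~\ref{example}. Then $s_0\cap t_0=0$. Moreover, if $\mbf 1=\eps_0+\dots+\eps_m$, then $\mbf 1\in s_0$ and $\eps_0-\mbf 1\in t_0$. Consider the following subspaces of $V\otimes V$:
\begin{gather*}
s=s_0\otimes V,\quad t=t_0\otimes V,\quad u=V\otimes s_0,\quad v=V\otimes t_0,\quad a=\R\eps_0\otimes V,\\
z=\operatorname{span}\{\eps_j\otimes\eps_j:1\leq j\leq m\},\qquad \Delta=z+\R(\eps_0\otimes\eps_0).
\end{gather*}
Hypotheses (1) and (3) of $\chi$ hold for these subspaces.

Let $S$ and $T$ be the orthogonal involutions of $V$ with fixed spaces $s_0$ and $t_0$. Both permute the basis vectors up to sign, so $\Delta$ is invariant under $S\otimes S$ and $T\otimes T$. The fixed spaces of these two involutions are $s\leftrightarrow u$ and $t\leftrightarrow v$. Hence $\Delta$ is invariant under the orthogonal projections onto $s\leftrightarrow u$ and $t\leftrightarrow v$. Thus hypothesis (2) holds with $\Delta$ in place of $z$.

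Let $D=(z'\wedge s)\vee(z'\wedge t)$. We claim that $\dim(a\wedge D)\leq1$. Suppose that
\[ \eps_0\otimes\eta=\sum_j\sigma_j\otimes\eps_j+\sum_j\tau_j\otimes\eps_j, \]
where the first sum lies in $z'\wedge s$ and the second in $z'\wedge t$. Then $\sigma_j\in s_0$, $\tau_j\in t_0$ and $\sigma_j+\tau_j=\eta_j\eps_0$. Since $s_0\cap t_0=0$, this forces $\sigma_j=\eta_j\mbf 1$. For $j\geq1$, the first sum is orthogonal to $\eps_j\otimes\eps_j$, which means that the $j$-th coordinate of $\sigma_j$ is zero. So $\eta_j=0$ for all $j\geq1$, and the claim follows.

Now let $m$ vary. Sasaki projections do not increase dimension, so the sequences of bounded dimension form a $p$-ideal $I$ of $\prod_m\mbf L(V_m\otimes V_m)$. Let $\mbf M$ be the corresponding quotient, which is a modular ortholattice. We use the letters above also for the sequences that they define.

Since $\Delta=z\vee(\Delta\wedge z')$ and $\Delta\wedge z'\in I$, the sequences $z$ and $\Delta$ have the same image in $\mbf M$. So all the hypotheses of $\chi$ hold in $\mbf M$. On the other hand, the $m$-th term of $a\wedge(a\wedge D)'$ has dimension at least $m$, so this sequence is not in $I$. Therefore $a\nleq D$ in $\mbf M$.
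\end{proof}

\begin{proof}[Proof of Theorem~\ref{quasi_theorem}]
The first assertion is given by Lemmas~\ref{chi_holds} and~\ref{chi_fails}. Let $\mbf N$ be the orthomodular lattice presented by the generators $s,t,u,v,a,z$ and the hypotheses of $\chi$. By Lemma~\ref{chi_fails}, the elements $a$ and $a\wedge((z'\wedge s)\vee(z'\wedge t))$ are distinct in $\mbf N$. By Lemma~\ref{chi_holds}, they are identified by every homomorphism into a $\sigma$-complete orthomodular lattice, and in particular into a finite one.
\end{proof}

\section{Proof of Theorem~\ref{last_theorem}}

By the Novikov-Boone theorem (see \cite[Chapter~12]{rotman}), there is a finitely presented group $G$ with unsolvable word problem. Fix a finite presentation of $G$ as a monoid, with generators $x_1,\dots,x_n$ and relations $U_j=V_j$.

We combine two old ideas. The first is to encode multiplication by composing perspectivities, as in von Neumann's coordinatization \cite{vN}. The second is to encode a group presentation by two commuting actions, as in Mihailova's theorem \cite{mihailova}.

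\begin{definition}
Take generators $d$, $e,f,g_1,\dots,g_n$ and $\bar e,\bar f,\bar g_1,\dots,\bar g_n$, and let
\[ \lambda_i=\varphi_e\varphi_f\varphi_{e'}\varphi_{g_i},\qquad \rho_i=\varphi_{\bar e}\varphi_{\bar f}\varphi_{\bar e'}\varphi_{\bar g_i}. \]
For a word $W=x_{i_1}\cdots x_{i_k}$ let $\lambda_W=\lambda_{i_1}\cdots\lambda_{i_k}$, the empty word giving the identity map. Let $\mbf P$ be the orthomodular lattice presented by these generators and the relations:
\begin{enumerate}[(1)]
\item each of $e,f,g_1,\dots,g_n$ commutes with each of $\bar e,\bar f,\bar g_1,\dots,\bar g_n$;
\item $\lambda_i(d)=\rho_i(d)$ for all $i$;
\item $\lambda_{U_j}(d)=\lambda_{V_j}(d)$ for all $j$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{word_problem}
For every word $W$, we have $\lambda_W(d)\wedge d'=0$ in $\mbf P$ if and only if $W=1$ in $G$. In particular, $\mbf P$ has an unsolvable word problem.
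\end{proposition}

\begin{proof}
By (1) and Lemma~\ref{sasaki}(3), every $\lambda_i$ commutes with every $\rho_k$. For each word $B$ there is a composite $\rho$ of the maps $\rho_k$ such that $\lambda_B(d)=\rho(d)$. This follows by induction on $B$, because $\lambda_i\rho(d)=\rho\lambda_i(d)=\rho\rho_i(d)$. Hence, for all words $A$ and $B$,
\[ \lambda_{AU_jB}(d)=\lambda_A\rho\lambda_{U_j}(d)=\lambda_A\rho\lambda_{V_j}(d)=\lambda_{AV_jB}(d). \]
So $W=1$ in $G$ implies $\lambda_W(d)=d$, and then $\lambda_W(d)\wedge d'=0$.

For the converse, let $H=\ell^2(G)\otimes\R^2\otimes\R^2$, where $\ell^2(G)$ is the real Hilbert space with orthonormal basis $(\delta_\gamma)_{\gamma\in G}$. Let $L_i\delta_\gamma=\delta_{x_i\gamma}$ and $R_i\delta_\gamma=\delta_{\gamma x_i}$. Let $E_{kl}$ be the matrix units for the basis $\eps_0,\eps_1$ of $\R^2$. Interpret $e$, $f$ and $g_i$ as the ranges of the orthogonal projections
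\[ 1\otimes E_{00}\otimes1,\qquad \tfrac12\sum_{k,l}1\otimes E_{kl}\otimes1,\qquad \tfrac12\big(1+L_i\otimes E_{10}\otimes1+L_i^{-1}\otimes E_{01}\otimes1\big). \]
Interpret $\bar e,\bar f,\bar g_i$ in the same way, with $R_i$ in place of $L_i$ and with the two factors $\R^2$ interchanged. Left and right translations commute, so relations (1) hold.

Put $\xi_\gamma=\delta_\gamma\otimes\eps_0\otimes\eps_0$. Projecting $\xi_\gamma$ successively onto $g_i$, $e'$, $f$ and $e$ gives $\frac14\xi_{x_i\gamma}$. Thus $\lambda_i(\R\xi_\gamma)=\R\xi_{x_i\gamma}$, and similarly $\rho_i(\R\xi_\gamma)=\R\xi_{\gamma x_i}$. If we interpret $d$ as $\R\xi_1$, then (2) and (3) hold, and we obtain a homomorphism $\mbf P\to\mbf L(H)$. When $W\neq1$ in $G$, it maps $\lambda_W(d)\wedge d'$ to $\R\xi_W\neq0$.
\end{proof}

We can now finish the proof of Theorem~\ref{last_theorem}, by an argument in the style of the Adian-Rabin theorem. Given a word $W$, let $k_W=\lambda_W(d)\wedge d'$. Let $\mbf Q_W$ be presented by the disjoint union of the presentations of $\mbf P$ and $\mbf N$, together with a new generator $h$ and the relations
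\[ k_W\vee h=1,\qquad k_W\vee h'=1. \]
This finite presentation can be computed from $W$.

\smallskip\noindent
\underline{Case 1}. $W=1$ in $G$.
\newline
Then $k_W=0$, so $h=h'=1$. Hence $\mbf Q_W$ has one element and is complete.

\smallskip\noindent
\underline{Case 2}. $W\neq1$ in $G$.
\newline
Form the horizontal sum of $\mbf P$, of the lattice $\mbf M$ of Lemma~\ref{chi_fails}, and of the four-element Boolean algebra $\{0,h,h',1\}$. This is their disjoint union with the bounds identified. It is an orthomodular lattice having the three summands as subalgebras, and nonzero elements of different summands have join $1$. Since $k_W\neq0$ in $\mbf P$, all the relations of $\mbf Q_W$ hold in it, with the generators of $\mbf N$ interpreted as in Lemma~\ref{chi_fails}. The conclusion of $\chi$ fails under this interpretation, and therefore it fails in $\mbf Q_W$. By Lemma~\ref{chi_holds}, $\mbf Q_W$ has no completion.

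\smallskip\noindent
Thus $\mbf Q_W$ has a completion if and only if $W=1$ in $G$, which is undecidable. \qed

\end{document}
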